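\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}

\title{Discrete analogues in geometric Ramsey theory:\\ Chromatic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\Q^d$ and $\R^d$ have the same chromatic number when $d\ge5$, and that for $d\ge3$ the chromatic number of $\R^d$ is attained by a Lebesgue measurable colouring. The first result comes from the Magyar--Stein--Wainger approximation of discrete spherical averages, applied along a chain of sublattices. It is false for $d=2,3,4$. The second comes from an orthogonality argument for discontinuous representations of $\R^d$. The lower bounds that Fourier analysis gives for measurable colourings therefore hold for all colourings, and for $d\ge5$ even for colourings of the rational points.
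\end{abstract}

\section{Introduction}

Because the sphere is curved, a large measurable subset of $\R^d$ must contain two points at a prescribed distance. This fact is the source of strong lower bounds in the Hadwiger--Nelson problem, but it has no evident bearing on colourings that are not measurable, or on colourings of a countable set such as $\Q^d$. Magyar, Stein and Wainger [MSW] showed that averages over lattice spheres can be compared with their continuous counterparts. We use that comparison to show that from dimension five on, the discrete and the continuous colouring problems have exactly the same answer.

For $X\subset\R^d$ and $r>0$, join two points of $X$ when their distance is $r$. Let $\chi(X,r)$ be the chromatic number of this graph. Let $\alpha(X,r)$ be the infimum, over finite nonempty $V\subset X$, of the largest proportion of $V$ occupied by an independent set. We omit $r$ when $r=1$.

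We begin with what is known in the continuous setting. Write $\chi_m(\R^d)$ for the least number of Lebesgue measurable independent sets that cover $\R^d$, and $m_1(\R^d)$ for the supremum of the upper densities of such sets. Then $\chi_m(\R^d)\ge 1/m_1(\R^d)$, and Fourier-analytic bounds for $m_1$ give
\begin{equation}\label{meas}
\chi_m(\R^3)\ge7,\quad \chi_m(\R^4)\ge11,\quad \chi_m(\R^5)\ge17,\quad
\chi_m(\R^d)\ge(1.268+o(1))^d .
\end{equation}
(See [DOV], [BPT]. The study of $\chi_m$ goes back to [F] and [Sz].)

The discrete analogues are $\chi(\Z^d,\sqrt n)$ and $\chi(\Q^d)$. For every integer $\lambda\ge1$,
\begin{equation}\label{chain}
\chi(\Z^d,\lambda)\le\chi(\Q^d)\le\chi(\R^d)\le\chi_m(\R^d).
\end{equation}
The middle two quantities have been estimated by separate constructions, with weaker results. These give $\chi(\R^3)\ge6$ [N], $\chi(\R^4)\ge9$ [EIL], $\chi(\R^5)\ge9$ [Ca] and $\chi(\Q^5)\ge8$ [Ci], and the exponential rates $1.239$ for $\R^d$ [R] and $1.199$ for $\Q^d$ [PR]. One might expect the inequalities in \eqref{chain} to be strict. We prove that for $d\ge5$ and suitable $\lambda$ they are all equalities.

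\begin{theorem}
Let $d\ge5$. There is an integer $n_*=n_*(d)$ such that
$$\chi(\Z^d,\sqrt n)=\chi(\R^d)$$
for every positive multiple $n$ of $n_*$. In particular,
$$\chi(\Q^d)=\chi(\R^d).$$
This value is attained by finite subgraphs of $\Q^d$ of arbitrarily large girth. Moreover $\alpha(\Q^d)=\alpha(\R^d)$.
\end{theorem}

Say that a set \emph{avoids} $D\subset(0,\infty)$ if no two of its points are at a distance belonging to $D$.

\begin{theorem}
Let $d\ge3$, and suppose that $\R^d$ is partitioned into arbitrary sets $A_1,\dots,A_k$, where $A_i$ avoids $D_i$. Then there is a partition into Lebesgue measurable sets with the same property. In particular,
$$\chi(\R^d)=\chi_m(\R^d).$$
Moreover $\alpha(\R^d)=m_1(\R^d)$.
\end{theorem}

\begin{corollary}
{\rm(a)} We have $\chi(\R^3)\ge7$, $\chi(\R^4)\ge11$, $\chi(\Q^5)=\chi(\R^5)\ge17$, and $\chi(\Q^d)\ge(1.268+o(1))^d$.

{\rm(b)} In every finite colouring of $\R^d$, $d\ge3$, some colour class realizes all sufficiently large distances.
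\end{corollary}

Part (a) follows from the two theorems and \eqref{meas}. For (b), let $D_i$ be the set of distances missed by the $i$th class and apply Theorem 2. One of the resulting measurable sets has positive upper density. Such a set realizes all large distances ([FKW], [Bo]), so the corresponding $D_i$ is bounded.

Theorem 1 fails for $d=2,3,4$, and the obstruction is the same one, at the prime $2$, that limits the maximal theorem of [MSW] to $d\geq5$. Theorem 2 fails for $d=1$. These examples are in Section 8. Our proof of Theorem 2 does not apply to the plane, and neither theorem determines the common value of the chromatic numbers. We work in ZFC.

The argument has three stages. First, in Sections 2 and 3, we round the Euclidean sphere to the lattice. Every finite unit-distance graph in $\R^d$ can be mapped at random into the lattice so that its edges are distributed according to the rounded sphere. These edges no longer have exactly the right length.

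The second stage, in Sections 4 and 5, replaces the rounded sphere by a measure carried by the exact sphere $|m|^2=n$. The uniform measure on that sphere will not do, since its Fourier transform has peaks at rational points which the rounded sphere lacks. We average instead over the intersections of the sphere with $\Z^d\supset M\Z^d\supset M^2\Z^d\supset\cdots$. At any given frequency the arithmetic peaks affect at most one term of this average. This proves Theorem 1.

The last stage, in Sections 6 and 7, proves Theorem 2. We make the colouring stationary and project it onto the vectors on which translations act continuously. The main point is that this projection preserves the forbidden distances.

Passing to a sublattice to neutralize small denominators is an idea from Magyar's theorem on distances in dense subsets of $\Z^d$ ([M]; see also [LM]). Davies [D] used Fourier analysis on discrete subgroups to treat non-measurable colourings. Unit-distance graphs of large girth and exponential chromatic number were constructed in [BD]. The work closest to Theorem 2 is the preprint [O], which we quote from memory and on which nothing below depends. It passes from arbitrary to weakly measurable colourings of the plane by projecting an isometry-invariant random colouring onto its continuous spectrum. Section 6 follows that general scheme. For $d\ge3$ one cannot average over all isometries, since they do not form an amenable group, and Section 7 uses a different argument.

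\section{Discrete analogues of unit-distance graphs}

Let $\sigma_r$ be the normalized surface measure on the sphere $|u|=r$ in $\R^d$, $d\geq2$. Let $\lfloor y\rfloor$ denote the coordinatewise integer part. Take $Y$ uniform in $[0,1)^d$ and $U$ independent of $Y$ with law $\sigma_r$, and define
$$b_r=\text{the law of }\lfloor Y+U\rfloor .$$
This is a finitely supported probability measure on $\Z^d$. For a measure $\mu$ on $\Z^d$ and an integer $h\ge1$, let $\mu^{(h)}$ be its image under $m\mapsto hm$. A \emph{sampled sphere} is a finite convex combination of measures $b_r^{(h)}$.

Put $\widehat\mu(\xi)=\sum_m\mu(m)e^{-2\pi i m\cdot\xi}$. For a real function $f$ on $Z_N=(\Z/N\Z)^d$, put
$$B_\mu(f)=N^{-d}\sum_{x\in Z_N}\sum_{m\in\Z^d}\mu(m)f(x)f(x+m).$$
Plancherel's identity on $Z_N$ gives
\begin{equation}\label{planch}
|B_\mu(f)-B_\nu(f)|\le\|\widehat\mu-\widehat\nu\|_\infty\; N^{-d}\sum_{x\in Z_N}f(x)^2 .
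\end{equation}

Let $G=(V,E)$ be a finite graph with $V\subset\R^d$, all of whose edges have length $1$. Write $i(G)$ for its independence number.

\begin{lemma}\label{sample}
Let $\nu$ be a sampled sphere. There is a random map $\varphi:V\to Z_N$ with the following properties. Each $\varphi(v)$ is uniform. For each edge $vv'$, the pair $(\varphi(v),\varphi(v'))$ has the law of $(x,x+m)$, where $x$ is uniform and $m$ is independent of $x$ with law $\nu$.
\end{lemma}

\begin{proof}
By mixing, it is enough to treat $\nu=b_r^{(h)}$. Choose $x\in Z_N$, $Y\in[0,1)^d$ and $O\in SO(d)$ uniformly and independently, and set
$$\varphi(v)=x+h\lfloor Y+rOv\rfloor .$$
Then $\varphi(v)$ is uniform and independent of $(Y,O)$. The fractional part $Y'$ of $Y+rOv$ is uniform in $[0,1)^d$ and independent of $O$. We have
$$\varphi(v')-\varphi(v)=h\lfloor Y'+rO(v'-v)\rfloor ,$$
and $rO(v'-v)$ has law $\sigma_r$.
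\end{proof}

\begin{proposition}\label{count}
Let $\nu$ be a sampled sphere.

{\rm(a)} If $G$ is not $k$-colourable, then every partition $Z_N=A_1\cup\dots\cup A_k$ satisfies
$$\sum_i B_\nu(1_{A_i})\ge 1/|E| .$$

{\rm(b)} Every $A\subset Z_N$ satisfies
$$N^{-d}|A|\,|V|\le i(G)+|E|\,B_\nu(1_A).$$
\end{proposition}

\begin{proof}
Pull the partition back by $\varphi$. At least one edge of $G$ is then monochromatic, while the expected number of monochromatic edges is $|E|\sum_iB_\nu(1_{A_i})$. This proves (a). The size of $\varphi^{-1}(A)$ is at most $i(G)$ plus the number of edges inside $\varphi^{-1}(A)$. Taking expectations proves (b).
\end{proof}

\section{The main term}

Let $\widehat\sigma$ be the Fourier transform of $\sigma_1$. We recall the decay estimate
\begin{equation}\label{decay}
|\widehat\sigma(\xi)|\le C(1+|\xi|)^{-(d-1)/2}.
\end{equation}
Here and below $C$ depends only on $d$. The next lemma says that $\widehat b_r$ behaves like the term with denominator $1$ in the circle method.

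\begin{lemma}\label{main}
For $r>0$ and $\xi\in\R^d$,

{\rm(a)} $\;|\widehat b_r(\xi)-\widehat\sigma(r\xi)|\le2\pi\sqrt d\,|\xi|$;

{\rm(b)} $\;|\widehat b_r(\xi)|\le C\big(1+r\dist(\xi,\Z^d)\big)^{-(d-1)/2}$.
\end{lemma}

\begin{proof}
Part (a) holds because $|\lfloor Y+U\rfloor-U|\le\sqrt d$.

For (b), let $\Lambda(u)=\prod_j(1-|u_j|)_+$. The probability that $\lfloor Y+u\rfloor=m$ is $\Lambda(m-u)$, so $b_r$ is the restriction of $\Lambda*\sigma_r$ to $\Z^d$. By Poisson summation,
$$\widehat b_r(\xi)=\sum_{l\in\Z^d}\widehat\Lambda(\xi+l)\,\widehat\sigma\big(r(\xi+l)\big),
\qquad \widehat\Lambda(\xi)=\prod_j\Big(\frac{\sin\pi\xi_j}{\pi\xi_j}\Big)^2 .$$
The numbers $\widehat\Lambda(\xi+l)$ are nonnegative and sum to $1$. Now apply \eqref{decay}.
\end{proof}

\section{Approximations}

In this section and the next, $d\ge5$. Let $r_d(n)$ be the number of $m\in\Z^d$ with $|m|^2=n$, and let $s_n$ be the uniform probability measure on these points. It is classical that
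\begin{equation}\label{rd}
C^{-1}n^{d/2-1}\le r_d(n)\le Cn^{d/2-1}\qquad(n\ge1).
\end{equation}
Given integers $M,J\ge1$ and a multiple $n$ of $M^{2J}$, put $n_j=n/M^{2j}$ and
\begin{equation}\label{munu}
\mu=\frac1J\sum_{j=0}^{J-1}s_{n_j}^{(M^j)},\qquad
\nu=\frac1J\sum_{j=0}^{J-1}b_{\sqrt{n_j}}^{(M^j)} .
\end{equation}
Then $\nu$ is a sampled sphere, and $\mu$ is a symmetric probability measure carried by $\{|m|^2=n\}$. By \eqref{rd}, $\max_m\mu(m)\to0$ as $n\to\infty$ with $M,J$ fixed.

\begin{proposition}\label{approx}
For every $\varepsilon>0$ there are $M$ and $J$ such that
$$\|\widehat\mu-\widehat\nu\|_\infty\le\varepsilon$$
for all sufficiently large multiples $n$ of $M^{2J}$.
\end{proposition}

We postpone the proof to Section 5 and first deduce Theorem 1. Identify $Z_N$ with the box $K=\{0,\dots,N-1\}^d$. If $|m|=\sqrt n$, then $x+m\notin K$ for at most a proportion $d\sqrt n/N$ of the points $x\in K$.

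\medskip\noindent\emph{The chromatic number.}
Let $k=\chi(\R^d)-1$. By the de Bruijn--Erd\H{o}s theorem [BE], some finite unit-distance graph $G=(V,E)$ in $\R^d$ is not $k$-colourable. Apply Proposition \ref{approx} with $\varepsilon=1/(2|E|)$. Choose a multiple $n_*$ of $M^{2J}$ so large that the conclusion holds for every positive multiple $n$ of $n_*$.

Fix such an $n$, put $\theta=1/(4|E|)$, and take $N\ge d\sqrt n/\theta$. Let $c$ be any $k$-colouring of $K$, with classes $A_i$. By Proposition \ref{count}(a) and \eqref{planch},
$$\sum_iB_\mu(1_{A_i})\ge\frac1{|E|}-\varepsilon=2\theta .$$
Discarding the pairs that wrap around the box, we obtain
\begin{equation}\label{super}
\sum_{\substack{x,y\in K\\ c(x)=c(y)}}\mu(y-x)\ge\theta|K| .
\end{equation}
So two points of $K$ at distance exactly $\sqrt n$ have the same colour, and $\chi(\Z^d,\sqrt n)\ge k+1=\chi(\R^d)$. The reverse inequality is immediate by scaling. Taking $n=n_*^2$ and using \eqref{chain} gives $\chi(\Q^d)=\chi(\R^d)$.

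\medskip\noindent\emph{Large girth.}
We apply the deletion method of Erd\H{o}s [E] to \eqref{super}. Fix $g\ge3$ and put $t=16(1+\log k)/\theta$. Choose a square multiple $n$ of $n_*$ so large that $g\,t^g\max\mu\le1$, and take $N$ as before. Retain each unordered pair $\{x,y\}\subset K$ independently with probability $t\mu(y-x)$.

For a fixed $k$-colouring, the expected number of retained monochromatic pairs is at least $t\theta|K|/2$, by \eqref{super}. By Chernoff's inequality, their number is at most $t\theta|K|/4$ with probability at most $e^{-t\theta|K|/16}=(ek)^{-|K|}$. There are $k^{|K|}$ colourings, and $t\theta/4\ge4$. Hence, with probability at least $1-e^{-|K|}$, every $k$-colouring has more than $4|K|$ retained monochromatic pairs.

The expected number of retained cycles of length at most $g$ is at most
$$\sum_{l=3}^g t^l|K|\,\mu^{*l}(0)\le g\,t^g|K|\max\mu\le|K| .$$
So with probability at least $1/2$ there are at most $2|K|$ of them. Both events therefore occur for some choice of pairs. Delete one edge from each short cycle. The remaining graph has girth greater than $g$ and is not $k$-colourable. Dividing by the integer $\sqrt n$ makes it a subgraph of $\Q^d$.

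\medskip\noindent\emph{The independence ratio.}
Now let $G=(V,E)$ be the unit-distance graph on an arbitrary finite set $V\subset\R^d$, and let $\varepsilon>0$. Choose a square $n$ for which Proposition \ref{approx} applies. Since $K/\sqrt n\subset\Q^d$, there is a set $A\subset K$ that avoids the distance $\sqrt n$ and has $|A|\ge\alpha(\Q^d)|K|$. Only pairs that wrap around contribute to $B_\mu(1_A)$, so
$$B_\nu(1_A)\le\varepsilon+d\sqrt n/N .$$
Apply Proposition \ref{count}(b), let $N\to\infty$, and then let $\varepsilon\to0$. This gives $\alpha(\Q^d)\le i(G)/|V|$. Hence $\alpha(\Q^d)\le\alpha(\R^d)$, and the reverse inequality is immediate. This proves Theorem 1, given Proposition \ref{approx}.

\section{Approximations, continued}

Our one input from the circle method is the following formula. It is [MSW, Proposition 4.1] for a single radius, written in terms of the multipliers (3.2)--(3.4) of that paper. For $d\ge5$ and $r=\sqrt n$, uniformly in $\xi$,
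\begin{multline}\label{msw}
\frac{r_d(n)}{r^{d-2}}\,\widehat s_n(\xi)
=c_d\sum_{q=1}^\infty\sum_{\substack{1\le a\le q\\(a,q)=1}}e^{-2\pi i na/q}
\sum_{l\in\Z^d}S(a/q,l)\,\Psi(q\xi-l)\,\widehat\sigma\big(r(\xi-l/q)\big)\\
+O(r^{2-d/2}).
\end{multline}
Here $c_d$ is a constant and $S(a/q,l)$ is a normalized Gauss sum, with $|S(a/q,l)|\le Cq^{-d/2}$. The smooth function $\Psi$ is supported in $[-\frac14,\frac14]^d$ and equals $1$ on $[-\frac18,\frac18]^d$. For each $q$ and $\xi$ at most one $l$ contributes. Thus the terms with $q>q_0$ add up to $O(q_0^{2-d/2})$.

\begin{lemma}\label{arcs}
Let $\delta>0$. There are $M$ and $L_0$ such that, for each $L\ge L_0$ and all $n$ sufficiently large in terms of $\delta$ and $L$, the following hold with $r=\sqrt n$.

{\rm(a)} If $r\dist(\xi,M^{-1}\Z^d)>L$, then $|\widehat s_n(\xi)|\le\delta$.

{\rm(b)} If $r|\xi|\le L$, then $|\widehat s_n(\xi)-\widehat\sigma(r\xi)|\le\delta$.
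\end{lemma}

\begin{proof}
Let $q_0$ be large and put $M=q_0!$. Every $l/q$ with $q\le q_0$ lies in $M^{-1}\Z^d$, and $\sum_q q^{1-d/2}<\infty$. So in case (a), \eqref{msw}, \eqref{decay} and \eqref{rd} give
$$|\widehat s_n(\xi)|\le C\big(L^{-(d-1)/2}+q_0^{2-d/2}+r^{2-d/2}\big).$$

In case (b), suppose that $r\ge8q_0L$. For $q\le q_0$ we then have $|q\xi|\le1/8$, so only $l=0$ contributes and $\Psi(q\xi)=1$. Hence
$$\frac{r_d(n)}{r^{d-2}}\,\widehat s_n(\xi)=\mathfrak S\,\widehat\sigma(r\xi)+O\big(q_0^{2-d/2}+r^{2-d/2}\big),$$
where $\mathfrak S$ does not depend on $\xi$. Subtract $\widehat\sigma(r\xi)$ times the same identity at $\xi=0$, and use \eqref{rd}. This gives
$$|\widehat s_n(\xi)-\widehat\sigma(r\xi)|\le C\big(q_0^{2-d/2}+r^{2-d/2}\big).$$
Choose $q_0$ and $L_0$ large in terms of $\delta$, and then take $r$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $\delta=\varepsilon/4$ and $J\ge4/\varepsilon$, and take $M$ and $L_0$ from Lemma \ref{arcs}. Fix $L\ge L_0$ so large that the bound in Lemma \ref{main}(b) is at most $\delta$ whenever $r\dist(\xi,\Z^d)>L$. Put $r_j=\sqrt{n_j}$. For large $n$, Lemma \ref{arcs} applies to every $n_j$ with $j<J$, and also $2\pi\sqrt d\,L/r_j\le\delta$.

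Fix $\xi$. Then $\widehat\mu(\xi)-\widehat\nu(\xi)$ is the average over $0\le j<J$ of
$$\Delta_j=\widehat s_{n_j}(M^j\xi)-\widehat b_{r_j}(M^j\xi).$$
The numbers
$$\rho_j=\sqrt n\,\dist(\xi,M^{-j}\Z^d)$$
are nonincreasing in $j$, and they satisfy
$$\rho_j=r_j\dist(M^j\xi,\Z^d),\qquad \rho_{j+1}=r_j\dist(M^j\xi,M^{-1}\Z^d).$$

Suppose $\rho_j\le L$. By periodicity we may replace $M^j\xi$ by a point $\eta$ with $r_j|\eta|\le L$. By Lemmas \ref{arcs}(b) and \ref{main}(a), both terms of $\Delta_j$ are within $\delta$ of $\widehat\sigma(r_j\eta)$. So $|\Delta_j|\le2\delta$.

Suppose $\rho_{j+1}>L$. Then also $\rho_j>L$. By Lemmas \ref{arcs}(a) and \ref{main}(b), both terms of $\Delta_j$ have modulus at most $\delta$. Again $|\Delta_j|\le2\delta$.

The remaining case is $\rho_j>L\ge\rho_{j+1}$. By monotonicity it occurs for at most one $j$, and there we use $|\Delta_j|\le2$. Therefore
$$|\widehat\mu(\xi)-\widehat\nu(\xi)|\le2\delta+2/J\le\varepsilon .\qedhere$$
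\end{proof}

\section{Measurable colourings}

From now on $d\ge3$. Suppose that $\R^d$, regarded as a discrete group, acts by measure-preserving maps on a probability space $(X,\mathbb P)$. Let $T_v$ be the associated orthogonal operators on the real Hilbert space $L^2(X)$. No regularity in $v$ is assumed.

For a linear subspace $W\subset\R^d$, put
$$H_W=\{g\in L^2(X):\ \|T_vg-g\|\to0\text{ as }v\to0\text{ in }W\}.$$
This is a closed subspace invariant under every $T_v$. So the orthogonal projection $\Pi_W$ onto it commutes with every $T_v$. Write $\Pi=\Pi_{\R^d}$.

The space $H_{\R^d}$ contains the constants, and it contains $g_+$ whenever it contains $g$. If $f\ge0$, then $(\Pi f)_+$ is at least as close to $f$ as $\Pi f$ is. Hence
\begin{equation}\label{pos}
\Pi1=1,\qquad \Pi f\ge0\ \text{ whenever } f\ge0 .
\end{equation}

Theorem 2 rests on two lemmas. The first is proved in Section 7.

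\begin{lemma}\label{key}
Let $f\in L^2(X)$ be nonnegative and let $r>0$. If $\langle T_uf,f\rangle=0$ for all $|u|=r$, then $\langle T_u\Pi f,\Pi f\rangle=0$ for all $|u|=r$.
\end{lemma}

The second removes exceptional null sets. It uses a translation-invariant lifting, as in [IT].

\begin{lemma}\label{lift}
To every measurable $A\subset\R^d$ one can assign a set $A^*$, differing from $A$ by a null set, so that the following hold.

{\rm(a)} If $A\cap(A-u)$ is null for all $u$ in a dense subset of $\{u:|u|\in D\}$, then $A^*$ avoids $D$.

{\rm(b)} If $A_1,\dots,A_k$ cover $\R^d$ up to a null set, then $A_1^*,\dots,A_k^*$ cover $\R^d$.
\end{lemma}

\begin{proof}
The measurable sets of density $1$ at the origin form a filter. Extend it to an ultrafilter $\mathcal U$ on the algebra of measurable sets. Then $\mathcal U$ contains every set of full measure and no null set. Put
$$A^*=\{x:\ A-x\in\mathcal U\}.$$
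This set contains every density point of $A$ and no density point of the complement of $A$. By Lebesgue's theorem it differs from $A$ by a null set.

For each cube $I$, the measure of $A\cap(A-u)\cap I$ is continuous in $u$. So in (a), $A\cap(A-u)$ is null whenever $|u|\in D$. If both $x$ and $x+u$ were in $A^*$, the null set $(A-x)\cap(A-x-u)$ would belong to $\mathcal U$, which is impossible.

In (b), the union of the sets $A_i-x$ belongs to $\mathcal U$ for every $x$. Hence one of them does.
\end{proof}

\noindent\emph{Colourings.}
Let $X$ be the set of all maps $c:\R^d\to\{1,\dots,k\}$ such that $c^{-1}(i)$ avoids $D_i$ for each $i$. It is nonempty by hypothesis, compact in the product topology, and invariant under translations. By the Markov--Kakutani theorem it carries a translation-invariant Radon probability measure $\mathbb P$.

Let $f_i$ be the indicator of $\{c:c(0)=i\}$, and put $g_i=\Pi f_i$. By \eqref{pos}, $g_i\ge0$ and $\sum_ig_i=1$. We have $\langle T_uf_i,f_i\rangle=0$ whenever $|u|\in D_i$, so Lemma \ref{key} gives
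\begin{equation}\label{gi}
\langle T_ug_i,g_i\rangle=0\qquad(|u|\in D_i).
\end{equation}

The map $v\mapsto T_vg_i$ is uniformly continuous into $L^2(X)$. Approximate it uniformly by step functions of $v$, with summable errors, and take the pointwise upper limit. This gives a jointly measurable function $F_i:\R^d\times X\to[0,1]$ such that, for every $v$, $F_i(v,\cdot)=T_vg_i$ almost everywhere.

Fix a countable dense subset $U_i$ of $\{u:|u|\in D_i\}$. By \eqref{gi} and Fubini's theorem, almost every $c\in X$ has the following property: for almost every $v$,
$$\sum_iF_i(v,c)=1,\qquad F_i(v,c)\,F_i(v+u,c)=0\quad(1\le i\le k,\ u\in U_i).$$
Fix such a $c$, and apply Lemma \ref{lift} to the sets $\{v:F_i(v,c)>0\}$. We obtain measurable sets that cover $\R^d$, the $i$th of which avoids $D_i$. Making them disjoint gives the required partition.

\medskip\noindent\emph{Densities.}
Let $A$ be measurable and independent, and let $V$ be finite. Then $\sum_{v\in V}1_A(x+v)$ is at most the independence number of $V$, for every $x$. Averaging over $x$ in large cubes shows that $m_1(\R^d)\le\alpha(\R^d)$.

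For the converse, let $X$ be the compact space of all independent subsets of $\R^d$. Take a F{\o}lner net of finite sets $V$ in the discrete abelian group $\R^d$. In each $V$ choose an independent set $A_V$ with $|A_V|\ge\alpha(\R^d)|V|$, and consider the law of $A_V-x$ with $x$ uniform in $V$. A weak-$*$ cluster point $\mathbb P$ of these laws is translation-invariant. The indicator $f$ of $\{A:0\in A\}$ satisfies $\int f\,d\mathbb P\ge\alpha(\R^d)$.

The function $g=\Pi f$ takes values in $[0,1]$ and has the same integral as $f$. Construct $F(v,A)$ from $g$ as above. In every cube, the set $\{v:F(v,A)>0\}$ has expected relative measure at least $\alpha(\R^d)$. By Fatou's lemma its upper density is at least $\alpha(\R^d)$ with positive probability. By Lemmas \ref{key} and \ref{lift}, almost surely it differs by a null set from an independent set. Hence $m_1(\R^d)\ge\alpha(\R^d)$. This proves Theorem 2, given Lemma \ref{key}.

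\section{Proof of Lemma \ref{key}}

We need to integrate functions that may not be measurable. By a theorem of Banach [Ba], the Lebesgue integral on a Euclidean plane $P$ extends to a positive linear functional $\beta$, defined on all bounded functions with bounded support and invariant under all isometries of $P$. Positivity implies the Cauchy--Schwarz inequality for $\beta$.

Let $P\subset\R^d$ be a two-dimensional subspace, which we identify with $\mathbb C$. Let $\omega$ be a unit vector orthogonal to $P$; this is where $d\ge3$ is needed. Let $\Omega\subset P$ be a disc centred at $0$ of radius less than $r$. For $m\in\Omega$ put
$$u(m)=m+\sqrt{r^2-|m|^2}\;\omega ,$$
so that $|u(m)|=r$. We claim that
\begin{equation}\label{vanish}
\beta\big(1_\Omega(m)\langle T_{u(m)}h,h\rangle\big)=0\qquad\text{for every } h\perp H_P .
\end{equation}

First we show that, for every complex number $z\ne0$,
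\begin{equation}\label{first}
\beta\big(1_\Omega(m)\langle T_{zm}h,h\rangle\big)=0 .
\end{equation}
Define $y\in L^2(X)$ by $\langle y,\phi\rangle=\beta\big(1_\Omega(m)\langle T_{zm}h,\phi\rangle\big)$ for all $\phi\in L^2(X)$. For $w\in P$, the translation invariance of $\beta$ gives
$$\langle T_{zw}y-y,\phi\rangle=\beta\big((1_{\Omega+w}-1_\Omega)(m)\,\langle T_{zm}h,\phi\rangle\big).$$
Therefore $\|T_{zw}y-y\|\le\|h\|\,|\Omega\triangle(\Omega+w)|$, which tends to $0$ with $w$. Thus $y\in H_P$. So $\langle y,h\rangle=0$, which is \eqref{first}.

Next we use the orthogonality device of Daboussi and K\'atai [K]. Take distinct complex numbers $z_1,\dots,z_J$ of modulus $1$. Replacing $m$ by $z_jm$ preserves $\beta$, $\Omega$ and the $\omega$-component of $u(m)$. So the left side of \eqref{vanish} equals
$$\beta\Big(1_\Omega(m)\Big\langle\frac1J\sum_jT_{z_jm}h,\ T_{m-u(m)}h\Big\rangle\Big).$$
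By Cauchy--Schwarz and \eqref{first}, its square is at most
$$\|h\|^2\,|\Omega|\;\frac1{J^2}\sum_{i,j}\beta\big(1_\Omega(m)\langle T_{(z_i-z_j)m}h,h\rangle\big)
=\frac{\|h\|^4|\Omega|^2}{J}.$$
Letting $J\to\infty$ proves \eqref{vanish}.

Now let $f$ be as in the lemma, and write
$$f=g+h'+h,\qquad g=\Pi f,\quad h'=\Pi_Pf-\Pi f,\quad h=f-\Pi_Pf .$$
The three terms lie in mutually orthogonal invariant subspaces. Hence, for $m\in\Omega$,
$$0=\langle T_{u(m)}g,g\rangle+\langle T_{u(m)}h',h'\rangle+\langle T_{u(m)}h,h\rangle .$$
Multiply by $1_\Omega/|\Omega|$ and apply $\beta$. The last term contributes $0$ by \eqref{vanish}, and the middle term contributes at least $-\|h'\|^2$. The first term is continuous in $m$. Shrinking $\Omega$ to a point, we obtain
\begin{equation}\label{plane}
\langle T_{r\omega}g,g\rangle\le\|\Pi_Pf-\Pi f\|^2\qquad\text{whenever }P\perp\omega .
\end{equation}

It remains to make the right side small by varying $P$. Fix a unit vector $\omega$. Choose lines $L_1,L_2,\dots$ through the origin which converge to a line orthogonal to $\omega$, and any $d$ of which span $\R^d$. Choose unit vectors $\omega_j\perp L_j$ with $\omega_j\to\omega$, and planes $P_j\supset L_j$ with $P_j\perp\omega_j$.

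Each $\Pi_{L_i}$ commutes with every $T_v$. It therefore preserves $H_{L_j}$, and so commutes with $\Pi_{L_j}$. A vector that is continuous along $d$ independent lines lies in $H_{\R^d}$. Thus the projections $\Pi_{L_j}-\Pi$ commute, and the product of any $d$ distinct ones is zero. Any finite sum of them then has norm at most $d-1$, so
$$\sum_j\|\Pi_{L_j}f-\Pi f\|^2\le(d-1)\|f\|^2 .$$
Since $H_{\R^d}\subset H_{P_j}\subset H_{L_j}$, it follows that $\|\Pi_{P_j}f-\Pi f\|\to0$. Apply \eqref{plane} to $\omega_j$ and $P_j$, and use the continuity of $v\mapsto T_vg$. We get $\langle T_{r\omega}g,g\rangle\le0$. The opposite inequality holds because $g\ge0$. This proves the lemma. \qed

\section{Counter-examples}

Some divisibility condition is needed in Theorem 1. If $n$ is odd, the parity of $x_1+\dots+x_d$ is a proper $2$-colouring of $\Z^d$ for the distance $\sqrt n$.

The condition $d\ge5$ is needed as well, by the known values of $\chi(\Q^d)$ in low dimensions ([W], [BP]). We recall the argument. Let $d\le4$, let $\lambda$ be a positive integer, and suppose $|m|=\lambda$.

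If $4\mid\lambda$, or if $2\mid\lambda$ and $d\le3$, then all coordinates of $m$ are even. The graph for $\lambda$ is then a disjoint union of copies of the graph for $\lambda/2$. For $d\le3$ this reduces matters to odd $\lambda$, where two colours suffice.

For $d=4$ there remains the case $\lambda\equiv2\pmod4$. Here either all $m_j$ are odd, or all are even and $\sum_jm_j/2$ is odd. So
$$x\mapsto\Big(x_1,\ \sum_j\lfloor x_j/2\rfloor\Big)\bmod 2$$
is a proper $4$-colouring.

Every finite subgraph of $\Q^d$ embeds in one of these lattice graphs. Hence $\chi(\Q^2)\le2$, $\chi(\Q^3)\le2$ and $\chi(\Q^4)\le4$. On the other hand, a regular simplex shows that $\chi(\R^d)\ge d+1$.

Finally, Theorem 2 fails for $d=1$. Take $D_1=D_2=\{1,\sqrt2\}$. Each coset of $\Z+\sqrt2\,\Z$ carries a copy of the square grid, so two colours suffice. A class in a proper $2$-colouring has periods $2$ and $2\sqrt2$, so if it is measurable, it is null or of full measure. Neither is possible, because translation by $1$ interchanges the two classes.

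\end{document}
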